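\documentclass[12pt,oneside,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm,enumerate}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\eps}{\epsilon}
\newcommand{\dif}{\mathrm{d}}
\newcommand{\mR}{\mathbb{R}}
\newcommand{\mZ}{\mathbb{Z}}
\newcommand{\mT}{\mathbb{T}}
\newcommand{\mS}{\mathbb{S}}
\newcommand{\mE}{\mathbb{E}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\Gr}{\mathrm{Gr}}
\newcommand{\dist}{\mathrm{dist}}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\allowdisplaybreaks

\begin{document}
\title[Multi-valued SDEs in growing dimension]{Large Deviations for Multi-valued Stochastic Differential Equations in Growing Dimension, and Convex Interface Models}
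\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study multivalued stochastic differential equations with additive noise of vanishing intensity, in spaces whose dimension grows so fast that the noise need not be small in norm. A law of large numbers for such equations implies Freidlin--Wentzell bounds, governed by a maximal monotone operator which in general is not the limit of the drifts. For convex gradient systems, a large deviation principle in equilibrium implies one for the dynamics. We deduce the hydrodynamic limit of the $\nabla\phi$ interface model for every coercive convex potential, hard constraints included, and its dynamical large deviation principle under a mild growth condition.
\end{abstract}

\maketitle

\section{Introduction}

Let $H$ be a separable Hilbert space, and let $H_n\subset H$ be finite dimensional subspaces with orthogonal projections $\Pi_n$. This paper is about the sequence of multivalued stochastic differential equations (MSDEs)
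\begin{equation}\label{eq}
\left\{\begin{array}{l}
\dif X^n(t)\in \Pi_nb(X^n(t))\dif t+\sqrt{\eps_n}\,\Pi_n\sigma\,\dif W(t)-A_n(X^n(t))\dif t,\\
X^n(0)=x_n\in\overline{D(A_n)}.
\end{array}\right.
\end{equation}
Here $A_n$ is a maximal monotone operator on $H_n$ whose domain has nonempty interior in $H_n$. The map $b:H\to H$ is Lipschitz, $\sigma$ is a bounded operator on $H$, $W$ is a cylindrical Brownian motion on $H$, and $\eps_n\to0$. No relation between $\eps_n$ and $\dim H_n$ is assumed.

For fixed $n$ the equation was solved by C\'epa \cite{Ce}. When the space and the operator do not depend on $n$, Ren, Xu and Zhang \cite{RXZ} proved the large deviation principle (LDP), for multiplicative noise and at the level of flows. Ren, Wu and Zhang \cite{RWZ} then let the coefficients vary with the noise intensity. In infinite dimensions there are LDPs for Hilbert--Schmidt noise \cite{Li,TV} and for lattice approximations \cite[Chapter 13]{FK}. In these works the noise disappears in the limit, and the limiting equation is found by deleting it.

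The equations of statistical mechanics are different, because $\eps_n\dim H_n$ does not tend to zero. The basic example is the Ginzburg--Landau $\nabla\phi$ interface model on the torus $\mT_N=(\mZ/N\mZ)^d$,
\begin{equation}\label{gl}
\dif\phi\in-\partial\cH_N(\phi)\dif t+\sqrt2\,\dif B,\qquad
\cH_N(\phi)=\sum_{k\in\mT_N}V(\nabla\phi(k)),
\end{equation}
with independent Brownian motions at the sites. After diffusive scaling it has the form \eqref{eq} in $H=L^2$, with $\eps_N=N^{-d}$ and $\dim H_N$ of order $N^d$. The noise is then of order one in $H$, and it changes the macroscopic drift: $V$ is replaced by the surface tension.

For smooth nearest neighbour potentials with $0<c_-\le V''\le c_+$, the hydrodynamic limit is due to Funaki and Spohn \cite{FS}, and the dynamical LDP to Funaki and Nishikawa \cite{FN}. Funaki \cite{Fu} added a wall. Armstrong and Dario \cite{AD} obtained rates of convergence, and Dario \cite{Da} treated smooth degenerate convex potentials with power growth. Some nonconvex perturbations are covered in \cite{DNV}, and $d=1$ is accessible by the entropy method \cite{GPV,DV}. The equilibrium theory \cite{DGI,Sh,KL} reaches much further than the dynamical one. For $d\ge2$ we know of no hydrodynamic limit for $V(p)=\sum_i|p_i|$ or for hard-core potentials, where \eqref{gl} is genuinely multivalued, and of no dynamical LDP beyond the uniformly convex case.

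We prove three results.
\begin{enumerate}[(1)]
\item If \eqref{eq} obeys a law of large numbers at the equilibria of affine drifts, then it obeys a law of large numbers and a weak LDP for every Lipschitz drift. The rate function is the Freidlin--Wentzell action of a maximal monotone operator $A$. A compactness condition gives the full LDP (Theorem \ref{T1}).
\item If $A_n$ is the subdifferential of a convex function and the Gibbs measures satisfy an LDP with good rate function $\Phi$, then the dynamics satisfies the LDP with $A=\partial\Phi$. Nothing else is required (Theorem \ref{T2}).
\item The hydrodynamic limit and the weak LDP hold for \eqref{gl} with \emph{every} coercive convex $V$. This includes vector valued fields, walls, and all initial data that converge in $L^2$. The full LDP holds if $V$ grows at least like $|p|^q$ with $q>2d/(d+2)$, and in particular for hard-core potentials with bounded gradients (Theorem \ref{T3}).
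\end{enumerate}
The results are qualitative, and they do not cover multiplicative noise.

Theorems \ref{T1} and \ref{T2} are stochastic counterparts of the convergence theorems of Brezis--Pazy \cite{BP} and Attouch \cite{At}. The closest probabilistic results known to us are the following. Ambrosio, Savar\'e and Zambotti \cite{ASZ} proved stability of Langevin dynamics under weak convergence of log-concave measures. Berman and \"Onnheim \cite{BO} derived mean field limits from convexity and convergence of free energies. Fathi \cite{Fa} reformulated dynamical LDPs as $\Gamma$-convergence statements.

Our method avoids both local equilibrium and It\^o's formula for $|X^n|^2$, whose correction term does not vanish. We compare $X^n$ with solutions that are driven by the same noise and stay near a fixed point of $H$. The noise cancels, as it does in \cite{FS}, and what remains is an approximate form of B\'enilan's definition of an integral solution \cite{Be}. Gaussian isoperimetry, used as in \cite{Le}, turns this pathwise statement into large deviation bounds. For the interface model we also need an equilibrium theory with no upper bound on $V$. We obtain it by passing from $L^1$ to $L^\infty$ neighbourhoods with Pr\'ekopa's theorem.

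Section 2 collects the known facts that we use, and Section 3 contains the theorems and their proofs. The letter $C$ stands for constants that may change from line to line.

\section{Preliminaries}

Fix $T>0$. We write $|\cdot|$ for the norm of $H$, and $\mS:=C([0,T];H)$, with the uniform norm $\|\cdot\|$. An operator $A$ is monotone if $\ip{y-y'}{z-z'}\ge0$ for all $(z,y),(z',y')$ in its graph $\Gr(A)$. By Minty's theorem, it is maximal monotone exactly when, in addition, $I+A$ is onto. For $g\in\mS$, $f\in L^1(0,T;H)$ and $z,y\in H$, put
\begin{multline*}
\cE(g,f;z,y):=\sup_{0\le s\le t\le T}\Big\{\tfrac12|g(t)-z|^2-\tfrac12|g(s)-z|^2\\
-\int_s^t\ip{f(r)-y}{g(r)-z}\dif r\Big\}\ge0 .
\end{multline*}

\begin{proposition}[{\cite[Chapter III]{Br}}]\label{Pdet}
Let $A$ be maximal monotone on $H$, $x\in\overline{D(A)}$ and $f\in L^1(0,T;H)$. There is exactly one $g\in\mS$ such that $g(0)=x$ and $\cE(g,f;z,y)=0$ for all $(z,y)\in\Gr(A)$. It is called the solution of $\dot g\in f-A(g)$.

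Two solutions satisfy $|g(t)-g'(t)|\le|x-x'|+\int_0^t|f-f'|$. If $x\in D(A)$ and $f\in W^{1,1}$, then $g$ is Lipschitz and the inclusion holds a.e. If $A$ is a subdifferential and $f\in L^2$, then $g$ is the unique path from $x$ that is locally absolutely continuous on $(0,T]$ and satisfies the inclusion a.e.
\end{proposition}

\begin{definition}
Let $w\in C([0,T];H_n)$ with $w(0)=0$, and let $f\in L^1(0,T;H)$. A continuous path $X$ in $\overline{D(A_n)}$ is a \emph{solution with noise $w$ and force $f$} if
$$X(t)=X(0)+w(t)+\int_0^t\Pi_nf(s)\dif s-K(t),$$
where $K$ is continuous and of finite variation, and $\ip{X-\alpha}{\dif K-\beta\,\dif t}\ge0$ for every continuous curve $(\alpha,\beta)$ in $\Gr(A_n)$.
\end{definition}

\begin{proposition}[\cite{Ce,Ra}]\label{Pce}
For each initial value in $\overline{D(A_n)}$ there is a unique solution. It depends continuously and nonanticipatively on the data, and it is the uniform limit of the solutions obtained from the Yosida approximations of $A_n$. Any two solutions satisfy $\ip{X-X'}{\dif K-\dif K'}\ge0$.
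\end{proposition}

It follows that two solutions $X,X'$ with the \emph{same} noise and with forces $f,f'$ satisfy, for $s\le t$,
\begin{align}
\tfrac12|X(t)-X'(t)|^2&\le\tfrac12|X(s)-X'(s)|^2+\int_s^t\ip{f-f'}{X-X'}\dif r,\label{c1}\\
|X(t)-X'(t)|&\le|X(s)-X'(s)|+\int_s^t|f-f'|\dif r.\label{c2}
\end{align}
By Picard iteration, in both propositions the force may contain a Lipschitz function of the unknown. Thus \eqref{eq} is solved path by path, with noise $w_n:=\sqrt{\eps_n}\,\Pi_n\sigma W$ and force $b(X^n)$.

We use Borell's inequality \cite{Bo} in the following form. If $G$ is closed and $P(w_n\in G)\ge1/2$, then for $r>0$
\begin{equation}\label{borell}
P\Big(w_n-\int_0^\cdot\Pi_n\sigma u\in G\text{ for some }u\text{ with }\|u\|_{L^2(0,T;H)}\le r\Big)\ge1-e^{-r^2/2\eps_n}.
\end{equation}
We also use Pr\'ekopa's theorem \cite{Pr}, which says that marginals of log-concave functions are log-concave.

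All LDPs have speed $1/\eps_n$. A \emph{weak} LDP consists of the lower bound for open sets and the upper bound for compact sets. A rate function is \emph{good} if its level sets are compact.

\begin{proposition}[{\cite[Theorem 4.1.11, Lemma 1.2.18]{DZ}, \cite[Chapter 3]{FK}}]\label{Pldp}
Suppose that for every $g\in\mS$
\begin{align*}
-I(g)&\le\lim_{\delta\to0}\liminf_n\eps_n\log P(\|X^n-g\|<\delta),\\
-I(g)&\ge\lim_{\delta\to0}\limsup_n\eps_n\log P(\|X^n-g\|<\delta).
\end{align*}
Then $I$ is lower semicontinuous and $X^n$ satisfies the weak LDP with rate function $I$. Suppose also that for all $M,\delta>0$ there is a finite union of sets of diameter at most $\delta$ which, for large $n$, contains $X^n$ with probability at least $1-e^{-M/\eps_n}$. Then $X^n$ is exponentially tight, the full LDP holds, and $I$ is good.
\end{proposition}

\section{Main Results and Proofs}

Our first hypothesis is a law of large numbers for affine drifts.
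\begin{enumerate}
\item[{\bf (H1)}] For every $\xi\in H$ there are a point $J\xi\in H$ and initial values in $\overline{D(A_n)}$ such that the solutions $Y^{n,\xi}$ of \eqref{eq} with $b(y)=\xi-y$ converge in probability in $\mS$ to the constant path $J\xi$.
\end{enumerate}
Under {\bf (H1)} we define the operator $A$ by
$$\Gr(A):=\{(J\xi,\ \xi-J\xi):\xi\in H\}.$$
The second hypothesis is a compactness condition.
\begin{enumerate}
\item[{\bf (H2)}] For all $\theta\in(0,T]$ and $R,\delta>0$ there is a finite set $F\subset D(A)$ with the following property. For large $n$, every solution $Z$ of \eqref{eq} with $b=0$ and a deterministic initial value of norm at most $R$ satisfies $P(\dist(Z(\theta),F)\le\delta)\ge1/2$.
\end{enumerate}

\begin{theorem}\label{T1}
Assume {\bf (H1)}. Then $A$ is maximal monotone. Let $b$ be Lipschitz and let $x_n\to x\in\overline{D(A)}$. For $u\in L^2(0,T;H)$, let $g^u$ solve
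$$\dot g^u\in b(g^u)+\sigma u-A(g^u),\qquad g^u(0)=x.$$
\begin{enumerate}[\rm(a)]
\item $X^n\to g^0$ in probability in $\mS$.
\item $X^n$ satisfies the weak LDP in $\mS$ with rate function
$$I(g):=\tfrac12\inf\{\|u\|_{L^2}^2:\ g^u=g\}.$$
\item If {\bf (H2)} also holds, then the full LDP holds and $I$ is good.
\end{enumerate}
\end{theorem}

Hypothesis {\bf (H1)} is a special case of conclusion (a), so it cannot be weakened. Hypothesis {\bf (H2)} cannot be dropped from (c). To see this, let $\sigma=I$, $b=0$, $x_n=0$, and let $A_n$ be $n$ times the rotation of $\mR^2$ by a right angle. Then $J=0$ and $I(g)=\infty$ for $g\ne0$, whereas $|X^n|$ has the law of $\sqrt{\eps_n}\,|W|$.

\medskip
Next we turn to gradient systems. Let $\Psi_n:H_n\to(-\infty,\infty]$ be convex and lower semicontinuous, and finite on some open set. Take
$$A_n=\partial\Psi_n,\qquad\sigma=\sqrt2\,I,\qquad\mu_n(\dif y)=c_ne^{-\Psi_n(y)/\eps_n}\dif y\ \text{ on }H_n .$$
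The constants $c_n>0$ are arbitrary, and $\mu_n$ may have infinite mass. Let $\nu_n^\xi$ be the probability measure proportional to $e^{-|y-\xi|^2/2\eps_n}\mu_n(\dif y)$. The following condition involves only the equilibrium.
\begin{enumerate}
\item[{\bf (S)}] There is a proper, convex, lower semicontinuous function $\Phi$ on $H$ such that for all $\xi\in H$ and $\lambda>0$
$$-\eps_n\log\int e^{-|y-\xi|^2/2\lambda\eps_n}\mu_n(\dif y)\ \longrightarrow\ \Phi_\lambda(\xi):=\inf_y\Big\{\Phi(y)+\frac{|y-\xi|^2}{2\lambda}\Big\}.$$
\end{enumerate}

\begin{theorem}\label{T2}
Condition {\bf (S)} implies {\bf (H1)} with $A=\partial\Phi$. If moreover $\nu_n^0$ is exponentially tight in $H$, then {\bf (H2)} holds. Both assumptions are satisfied whenever the $\mu_n$ are probability measures obeying an LDP in $H$ with a good rate function $\Phi$.
\end{theorem}

In this case Proposition \ref{Pdet} gives
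\begin{equation}\label{rate}
I(g)=\frac14\int_0^T\dist\big(b(g(t))-\dot g(t),\ \partial\Phi(g(t))\big)^2\dif t
\end{equation}
if $g(0)=x$ and $g$ is locally absolutely continuous on $(0,T]$, and $I(g)=\infty$ otherwise.

\medskip
Finally we consider the interface model. A configuration is a map $\phi:\mT_N\to\mR^m$, and $\nabla\phi(k):=(\phi(k+e_i)-\phi(k))_{i\le d}\in\mR^{m\times d}$. We assume:
\begin{enumerate}
\item[{\bf (V)}] $V:\mR^{m\times d}\to[0,\infty]$ is convex and lower semicontinuous, $V(p)\to\infty$ as $|p|\to\infty$, and $0$ lies in $O:=\mathrm{Int}\{V<\infty\}$. The set $\cC\subset\mR^m$ is closed and convex with nonempty interior.
\end{enumerate}
In particular $V(p)\ge c|p|-C$ for some $c>0$. The field is confined by the condition $\phi(k)\in N\cC$; thus $\cC=\mR^m$ means no confinement, and $\cC=[0,\infty)$ is a wall. The dynamics is \eqref{gl}, with the convex indicator function of this constraint added to $\cH_N$. A macroscopic tilt $p_0\in O$ is obtained by using $V(p_0+\cdot)$.

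Let $H=L^2(\mT^d;\mR^m)$, where $\mT^d=\mR^d/\mZ^d$. We identify $\phi$ with the step function $h(x)=N^{-1}\phi(\lfloor Nx\rfloor)$; these functions form $H_N$. Put $\Psi_N(h)=N^{-d}\cH_N(\phi)$ if $h$ takes its values in $\cC$, and $\Psi_N(h)=\infty$ otherwise. Then
$$h^N(t,x):=N^{-1}\phi(N^2t,\lfloor Nx\rfloor)$$
solves \eqref{eq} with $\eps_N=N^{-d}$, $b=0$, $\sigma=\sqrt2\,I$ and $A_N=\partial\Psi_N$.

Let $Q_\ell=\{0,\dots,\ell-1\}^d$, and call $\{1,\dots,\ell-1\}^d$ its interior. For $p\in O$ set
$$\tau_\ell(p):=-\ell^{-d}\log\int\exp\Big(-\sum_{k\in Q_\ell}V(p+\nabla\psi(k))\Big)\dif\psi,$$
where $\psi$ ranges over the fields on $\mZ^d$ that vanish off the interior of $Q_\ell$. We show below that the surface tension $\tau=\lim_\ell\tau_\ell$ exists on $O$. We extend it to $\overline O$ as its lower semicontinuous hull, and by $+\infty$ elsewhere. With standard mollifiers $\rho_r$, define
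\begin{equation}\label{Phi}
\Phi(h):=\sup_{r>0}\int_{\mT^d}\tau(\nabla(\rho_r*h))\dif x\quad\text{if }h\in\cC\text{ a.e.},
\end{equation}
and $\Phi(h):=\infty$ otherwise. For $h\in W^{1,1}$ the supremum equals $\int\tau(\nabla h)$, by Jensen's inequality and Fatou's lemma.

\begin{theorem}\label{T3}
Assume {\bf (V)}. Let $h^N(0)\in\overline{D(A_N)}$ be any sequence converging in $L^2$, with limit $h_0$.
\begin{enumerate}[\rm(a)]
\item $h^N$ converges in probability in $C([0,T];L^2)$ to the solution of $\dot h\in-\partial\Phi(h)$, $h(0)=h_0$. For $\cC=\mR^m$ this is the gradient flow formulation of $\partial_th=\mathrm{div}\,D\tau(\nabla h)$.
\item $h^N$ satisfies the weak LDP in $C([0,T];L^2)$, with speed $N^d$ and with the rate function \eqref{rate} for $b=0$.
\item The full LDP holds, and the rate function is good, if the sets
$$\cK_M:=\bigcup_N\{h\in H_N:\ \Psi_N(h)\le M,\ |h|\le M\}$$
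are relatively compact in $L^2$. This is so if $V(p)\ge c|p|^q-C$ for some $q>2d/(d+2)$, and also if $\cC$ is bounded.
\end{enumerate}
\end{theorem}

\begin{remark}
Part (c) covers every $V$ when $d=1$, and every $V$ with bounded domain in all dimensions. It also covers the interlacing (bead) model, in which $d=2$, $m=1$ and the only interaction is the constraint $p_i\ge-a_i$, with $a_i>0$. Indeed, adding $\sum_i(p_i+a_i)$ makes $V$ coercive and changes $\cH_N$ only by a constant. The constraint bounds the oscillation of $h$, so $\cK_M$ is bounded in $BV\cap L^\infty$.
\end{remark}

\subsection{Proof of Theorem \ref{T1}}

\begin{lemma}\label{L1}
The point $J\xi$ is determined by $\xi$, the map $J$ is $1$-Lipschitz, and $A$ is maximal monotone.
\end{lemma}
\begin{proof}
Apply \eqref{c1} on $[0,T]$ to $Y^{n,\xi}$ and $Y^{n,\xi'}$, and let $n\to\infty$. With $z=J\xi$ and $z'=J\xi'$ we get $\ip{(\xi-z)-(\xi'-z')}{z-z'}\ge0$. This gives the first two claims and the monotonicity of $A$. By construction $I+A$ is onto.
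\end{proof}

Fix a dense sequence $\xi_j$ in $H$, and put $z_j=J\xi_j$ and $y_j=\xi_j-z_j$. The pairs $(z_j,y_j)$ are dense in $\Gr(A)$. By {\bf (H1)} and a diagonal argument, there are integers $k_n\to\infty$ and compact sets $G_n$ of noise paths such that $P(w_n\in G_n)\to1$ and
\begin{equation}\label{good}
\|Y^{n,\xi_j}-z_j\|\le1/k_n\quad\text{for all }j\le k_n\text{ and every noise in }G_n.
\end{equation}
An \emph{$r$-controlled path} at level $n$ is a solution $X$ that starts from $x_n$, has noise in $G_n$, and has force $f=b(X)+\sigma u$ with $\|u\|_{L^2}\le r$. By \eqref{borell}, for large $n$ the process $X^n$ is an $r$-controlled path on an event $\Omega_{n,r}$ with
\begin{equation}\label{Om}
P(\Omega_{n,r}^c)\le e^{-r^2/2\eps_n}.
\end{equation}
The control $u$ need not be adapted, since everything below is pathwise.

\begin{lemma}\label{L2}
Fix $r$. There is $R$ such that, for large $n$, all $r$-controlled paths satisfy $\|X\|+\|b(X)\|\le R$. As $n\to\infty$, uniformly over these paths,
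\begin{equation}\label{def}
\cE(X,f;z,y)\to0\quad\text{for each }(z,y)\in\Gr(A).
\end{equation}
Moreover, for each $j$, uniformly over these paths and over $s\le t$,
\begin{equation}\label{one}
|X(t)-z_j|\le|X(s)-z_j|+(R+|y_j|)(t-s)+\|\sigma\|r\sqrt{t-s}+o(1).
\end{equation}
\end{lemma}
\begin{proof}
Compare $X$ with the path $Y^{n,\xi_j}$ that has the same noise. By \eqref{good}, this path tends uniformly to $z_j$ and its force tends uniformly to $y_j$. For $j=1$, inequality \eqref{c2} and Gronwall's lemma give the bound $R$. Then \eqref{c2} gives \eqref{one}, and \eqref{c1} gives \eqref{def} for $(z_j,y_j)$. Finally, $\cE(X,f;\cdot,\cdot)$ is Lipschitz on bounded sets, uniformly over the paths considered, so \eqref{def} extends to $\Gr(A)$ by density.
\end{proof}

The next lemma is B\'enilan's doubling argument with an error term. It requires no compactness or equicontinuity of the approximating paths.

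\begin{lemma}\label{L3}
Let $X_n$ be bounded in $\mS$ and $f_n$ bounded in $L^2(0,T;H)$. Assume that $\cE(X_n,f_n;z,y)\to0$ for each $(z,y)\in\Gr(A)$. Let $g$ solve $\dot g\in f-A(g)$ with $g(0)=x$, and put $D_n=X_n-g$. Then, uniformly in $t\le T$,
$$\tfrac12|D_n(t)|^2\le\tfrac12|D_n(0)|^2+\int_0^t\ip{f_n-f}{D_n}\dif r+o(1).$$
\end{lemma}
\begin{proof}
By the stability estimate in Proposition \ref{Pdet}, we may assume that $x\in D(A)$ and $f\in W^{1,1}$. Then $g$ is Lipschitz, and $y:=f-\dot g$ is bounded, with $y(s)\in A(g(s))$ for a.e.\ $s$. Redefine $y(0)$ so that the inclusion also holds at $s=0$. The functions
$$e_n(s):=\cE(X_n,f_n;g(s),y(s))$$
are uniformly bounded, and they tend to $0$ a.e.\ and at $s=0$.

Let $\gamma=\frac12|D_n|^2$ and $0\le t-s\le\theta\le1$. By convexity,
$$\gamma(t)\le\tfrac12|X_n(t)-g(s)|^2-\ip{g(t)-g(s)}{D_n(t)}.$$
We bound the first term on the right by the definition of $e_n(s)$, and use the Lipschitz continuity of $g$. This gives
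\begin{multline}\label{dbl}
\gamma(t)-\gamma(s)\le\int_s^t\ip{f_n(r)-y(s)}{D_n(r)}\dif r-\ip{g(t)-g(s)}{D_n(t)}\\
+C\theta\int_s^t(1+|f_n|)\dif r+e_n(s).
\end{multline}
In particular,
\begin{equation}\label{dbl2}
\gamma(t)\le\gamma(s)+C\sqrt\theta+e_n(s).
\end{equation}

Now fix $t_0\in[\theta,T]$. Take $t=s+\theta$ in \eqref{dbl}, integrate over $s\in[0,t_0-\theta]$, and divide by $\theta$. As $\theta\to0$, the averages $\theta^{-1}\int_{r-\theta}^ry$ and $\theta^{-1}(g(r)-g(r-\theta))$ converge in $L^1$ to $y$ and $\dot g$. Since $D_n$ is bounded and $y+\dot g=f$, we obtain
$$\frac1\theta\int_{t_0-\theta}^{t_0}\gamma-\frac1\theta\int_0^\theta\gamma\le\int_0^{t_0}\ip{f_n-f}{D_n}\dif r+\omega(\theta)+\frac1\theta\int_0^Te_n .$$
Here $\omega(\theta)\to0$ as $\theta\to0$, and $\omega$ does not depend on $n$ or $t_0$. By \eqref{dbl2}, the left side is at least
$$\gamma(t_0)-\gamma(0)-C\sqrt\theta-e_n(0)-\frac1\theta\int_0^Te_n.$$
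For $t_0<\theta$ we use \eqref{dbl2} directly, with $s=0$. It remains to let $n\to\infty$ and then $\theta\to0$.
\end{proof}

\begin{lemma}\label{L4}
Assertion {\rm(a)} holds. Moreover, for all $u\in L^2(0,T;H)$ and $\delta>0$,
$$\liminf_n\eps_n\log P(\|X^n-g^u\|<\delta)\ge-\tfrac12\|u\|_{L^2}^2.$$
\end{lemma}
\begin{proof}
Let $X_n$ be any controlled paths with the fixed control $u$. By Lemma \ref{L2}, we may apply Lemma \ref{L3} with $g=g^u$ and $f_n-f=b(X_n)-b(g^u)$. Gronwall's lemma gives $\|X_n-g^u\|\to0$. The noises in $G_n$ were arbitrary, so the convergence is uniform over $G_n$. The case $u=0$ is (a).

For general $u$ and large $n$, the event $\{\|X^n-g^u\|<\delta\}$ contains the event $\{w_n-\int_0^\cdot\Pi_n\sigma u\in G_n\}$. By the Cameron--Martin formula, the latter has probability
$$\mE\Big[1_{G_n}(w_n)\exp\Big(-\frac1{\sqrt{\eps_n}}\int_0^T\ip{u}{\dif W}-\frac{\|u\|_{L^2}^2}{2\eps_n}\Big)\Big].$$
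Chebyshev's inequality gives $P(\int_0^T\ip{u}{\dif W}>2\|u\|_{L^2})\le1/4$. Hence this expectation is at least
$\frac14\exp(-2\|u\|_{L^2}/\sqrt{\eps_n}-\|u\|_{L^2}^2/2\eps_n)$ for large $n$.
\end{proof}

\begin{lemma}\label{L5}
For every $g\in\mS$,
$$\lim_{\delta\to0}\limsup_n\eps_n\log P(\|X^n-g\|<\delta)\le-I(g).$$
\end{lemma}
\begin{proof}
Suppose that the left side exceeds $-r^2/2$. By \eqref{Om}, there are $n_k\to\infty$ such that $\{\|X^{n_k}-g\|<1/k\}$ meets $\Omega_{n_k,r}$. So there are $r$-controlled paths $X_k$ at level $n_k$, with controls $u_k$, that converge uniformly to $g$. Along a subsequence, $u_k$ converges weakly to some $u$ with $\|u\|_{L^2}\le r$. Passing to the limit in \eqref{def} for fixed $s\le t$, we find
$$\cE(g,b(g)+\sigma u;z,y)=0\quad\text{for all }(z,y)\in\Gr(A).$$
Also $g(0)=x$. Hence $g=g^u$ and $I(g)\le r^2/2$.
\end{proof}

\begin{lemma}\label{L6}
Under {\bf (H2)}, the covering condition of Proposition \ref{Pldp} holds.
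\end{lemma}
\begin{proof}
Fix $r,\delta>0$, and let $R$ be as in Lemma \ref{L2}. Choose $i$ with $|z_i-x|<\delta$, and then $\theta\le T$ with
$$(R+|y_i|)\theta+\|\sigma\|r\sqrt\theta\le\delta .$$
By \eqref{one}, for large $n$ we have $|X^n(t)-z_i|\le3\delta$ for $t\le\theta$ on $\Omega_{n,r}$.

Take $F$ from {\bf (H2)}. At the cost of replacing $\delta$ by $2\delta$ there, we may assume that $F\subset\{z_j\}$. For $t\in[\theta,T]$, let $Z$ be the solution on $[t-\theta,t]$ that starts from $X^n(t-\theta)$, has zero force, and is driven by the increments of $w_n$. Condition on the past at time $t-\theta$, on the event $|X^n(t-\theta)|\le R$. Then {\bf (H2)}, \eqref{borell} and \eqref{c2} show that
$$\dist(Z(t),F)\le2\delta+\|\sigma\|r\sqrt\theta$$
with conditional probability at least $1-e^{-r^2/2\eps_n}$. On $\Omega_{n,r}$ we also have $|X^n(t)-Z(t)|\le R\theta$. Therefore
$$P(\dist(X^n(t),F)>3\delta)\le2e^{-r^2/2\eps_n}.$$

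Apply this at the points of a finite grid in $[\theta,T]$ that contains $\theta$. Choose its mesh $\theta'\le\theta$ so that $\theta'|y_j|\le\delta$ for the finitely many indices $j$ used in $F$, and use \eqref{one} between the grid points. Outside an event of probability $Ce^{-r^2/2\eps_n}$, the path $X^n$ is then within $6\delta$ of one of finitely many step functions. These functions and $C$ do not depend on $n$, and $r,\delta$ are arbitrary.
\end{proof}

Lemmas \ref{L1} and \ref{L4}--\ref{L6}, together with Proposition \ref{Pldp}, prove Theorem \ref{T1}.

\subsection{Proof of Theorem \ref{T2}}

\begin{lemma}\label{L7}
Condition {\bf (S)} implies {\bf (H1)} with $J=(I+\partial\Phi)^{-1}$.
\end{lemma}
\begin{proof}
Let $z=(I+\partial\Phi)^{-1}\xi$, which is the minimizer of $\Phi+\frac12|\cdot-\xi|^2$. The function $\frac12|y-\xi|^2-\frac14|y-z|^2$ differs from $\frac14|y-(2\xi-z)|^2$ by a constant. So {\bf (S)}, used with $\lambda=1$ and with $\lambda=2$, gives
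\begin{multline*}
\lim_n\eps_n\log\int e^{|y-z|^2/4\eps_n}\nu_n^\xi(\dif y)\\
=\Phi_1(\xi)-\inf_y\big\{\Phi(y)+\tfrac12|y-\xi|^2-\tfrac14|y-z|^2\big\}=0 .
\end{multline*}
The last equality holds because $\Phi(y)+\frac12|y-\xi|^2\ge\Phi_1(\xi)+\frac12|y-z|^2$. By Jensen's inequality,
\begin{equation}\label{conc}
\int|y-z|^2\nu_n^\xi(\dif y)\to0.
\end{equation}

Let $Y$ solve \eqref{eq} with $b(y)=\xi-y$ and with an initial value of law $\nu_n^\xi$, independent of $W$. Put $G(y)=(1+|y-z|^2)^{1/2}$. We claim that $Y$ is stationary and that
\begin{equation}\label{LZ}
P\Big(\sup_{t\le T}|G(Y(t))-G(Y(0))|>\delta\Big)\le C\eps_nT/\delta^2,
\end{equation}
where $C$ is universal.

To prove this, first replace the potential $\Psi_n+\frac12|\cdot-\xi|^2$ by its Moreau regularization, and $\nu_n^\xi$ by the corresponding Gibbs measure. The drift is then Lipschitz, and the process is stationary and reversible. It\^o's formula, applied forwards and backwards in time as in \cite{LZ}, gives
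$$G(Y(t))-G(Y(0))=\tfrac12M_t-\tfrac12(\widehat M_T-\widehat M_{T-t}).$$
Here $M$ and $\widehat M$ are martingales, in the forward and backward filtrations, with brackets at most $2\eps_nt$. Doob's inequality gives \eqref{LZ}. When the regularization is removed, the Gibbs measures converge in total variation, and the solutions converge by Proposition \ref{Pce}. This proves the claim.

By \eqref{conc} and \eqref{LZ}, $\|Y-z\|\to0$ in probability. By \eqref{conc} there are also points $z_n'\in\overline{D(A_n)}$ converging to $z$. By \eqref{c1}, the solution started from $z_n'$ stays within $|z_n'-Y(0)|$ of $Y$, so it converges to $z$ as well.
\end{proof}

\begin{lemma}\label{L8}
If {\bf (S)} holds and $\nu_n^0$ is exponentially tight, then {\bf (H2)} holds.
\end{lemma}
\begin{proof}
The $\mu_n$-measure of a ball $B(\xi,\eta)$ is at most $e^{\eta^2/2\lambda\eps_n}$ times the integral in {\bf (S)}, and $\Phi_\lambda\uparrow\Phi$ as $\lambda\to0$. So, given $M$, each point where $\Phi=\infty$ has a neighbourhood of $\nu_n^0$-measure at most $e^{-M/\eps_n}$ for large $n$. Every other point lies in $\overline{D(A)}$. Covering the compact sets given by exponential tightness, we find for all $M,\delta>0$ a finite set $F\subset D(A)$ such that, for large $n$,
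\begin{equation}\label{nuF}
\nu_n^0(\dist(\cdot,F)>\delta/2)\le e^{-M/\eps_n}.
\end{equation}

We now use a coupling by change of measure, in the manner of \cite{Wa}. Let $Z$ be as in {\bf (H2)}, and let $Y$ be the stationary process of Lemma \ref{L7} with $\xi=0$. Comparing them by \eqref{c2} and using \eqref{conc}, we get $\sup_{t\le T}\mE|Z(t)|^2\le C$ for large $n$. Let $Y'$ start from $Y(0)$, with noise $w_n$ and force $\kappa(Z-Y')$. By \eqref{c1},
$$|Z(t)-Y'(t)|\le e^{-\kappa t}|Z(0)-Y(0)| .$$
Fix $\kappa$ so large that $P(|Z(\theta)-Y'(\theta)|>\delta/2)\le1/4$ for large $n$.

The process $Y'$ solves the equation of $Y$ with the additional adapted force $v=Y'+\kappa(Z-Y')$. We have $\mE\int_0^\theta|v|^2\le C_0$, where $C_0$ does not depend on $n$, $Z(0)$ or $M$. By Girsanov's theorem, the law of $Y'(\theta)$ has relative entropy at most $C_0/4\eps_n$ with respect to $\nu_n^0$. The entropy inequality and \eqref{nuF} give
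$$P(\dist(Y'(\theta),F)>\delta/2)\le\frac{C_0/4+\eps_n\log2}{M}.$$
This is at most $1/4$ if $M$ is chosen large enough, and {\bf (H2)} follows.
\end{proof}

Finally, let the $\mu_n$ be probability measures obeying an LDP with good rate function $\Phi$. By Pr\'ekopa's theorem, $\xi\mapsto\mu_n(B(\xi,\eta))$ is log-concave, so $\Phi$ is convex. Varadhan's lemma gives {\bf (S)}. In a Polish space an LDP with good rate function implies exponential tightness of the sequence \cite[Exercise 4.1.10]{DZ}. Since $\nu_n^0\le e^{C/\eps_n}\mu_n$, the measures $\nu_n^0$ are exponentially tight too. This completes the proof of Theorem \ref{T2}.

\subsection{Proof of Theorem \ref{T3}}

Let $\mu_N^\circ$ be the image of $e^{-\cH_N(\phi)}\dif\phi$ under $\phi\mapsto h$. Let $\mu_N$ be its restriction to the $\cC$-valued functions. We have to verify {\bf (S)} for $\mu_N$.

The functions $\tau_\ell$ are convex, by Pr\'ekopa's theorem. Restricting the integral to small $\psi$ shows that they are bounded above on compact subsets of $O$, uniformly in $\ell$. They are also uniformly bounded below. To see this, use $V\ge c|p|-C$ and integrate successively along the lines parallel to $e_1$.

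Call a profile $g:\mT^d\to\mR^m$ \emph{regular} if it is smooth and $\nabla g$ takes its values in $O$. Put
$$m_N(g,\delta):=N^{-d}\log\mu_N^\circ(\|h-g\|_\infty\le\delta),\qquad g_N(k):=Ng(k/N).$$
For regular $g$, fix a compact neighbourhood $O'\subset O$ of the range of $\nabla g$. In the next two proofs, errors are absorbed into a small convex weight placed on a point of $O'$. This device is familiar from the homogenization of convex integrals \cite{Mu}.

\begin{lemma}\label{L9}
Let $g$ be regular and $s\in(0,1/2)$. For all $\ell\ge2$ and $\delta>0$,
$$\liminf_Nm_N(g,\delta)\ge-\int\tau_\ell(\nabla g)\dif x-C_gs-C_{g,s}/\ell .$$
\end{lemma}
\begin{proof}
Tile $\mT_N$ by $\lfloor N/\ell\rfloor^d$ translates $Q^j$ of $Q_\ell$, leaving $O(\ell N^{d-1})$ sites uncovered. Let $p_j$ be the value of $\nabla g$ at the corner of $Q^j/N$. Consider the configurations
$$\phi=g_N+(1-s)\psi+\chi .$$
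Here $\psi$ is supported on the interiors of the boxes and $|\psi(k)|\le R$, while $\chi$ is supported on the remaining sites and $|\chi(k)|\le\eta$. For large $N$, all of them satisfy $\|h-g\|_\infty\le\delta$.

For $k\in Q^j$ we have $\nabla\phi(k)=(1-s)(p_j+\nabla\psi(k))+sp'$, where
$$p'=p_j+s^{-1}\big(\nabla g_N(k)-p_j+\nabla\chi(k)\big).$$
If $\eta=\eta(g,s)$ is small and $N$ is large, then $p'\in O'$. Since $V$ is convex and nonnegative,
$$V(\nabla\phi(k))\le V(p_j+\nabla\psi(k))+C_gs .$$
Here $\nabla\psi(k)$ involves only the values of $\psi$ in $Q^j$. At the uncovered sites $\nabla\psi=0$, so $V(\nabla\phi)\le C_g$.

Now integrate over $\psi$ and $\chi$. The Jacobian is at least $(1-s)^{mN^d}$, and $\chi$ lives on at most $dN^d/\ell+o(N^d)$ sites. We obtain the claim with $\tau_\ell$ replaced by its version restricted to $|\psi|\le R$. That version is convex and finite on $O$, hence continuous, so the Riemann sums do converge. Let $R\to\infty$ and use monotone convergence.
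\end{proof}

\begin{lemma}\label{L10}
Let $g$ be regular and $s\in(0,1/2)$. Suppose that the integer $M$ is large, depending on $g,s$, and that $\delta$ is small, depending on $g,s,M$. Then, with $\ell=\lfloor N/M\rfloor$,
$$m_N(g,\delta)\le-\Big(\frac{\ell}{N}\Big)^d\sum_{j\in Q_M}\tau_\ell(\nabla g(j/M))+C_gs+o(1)\quad\text{as }N\to\infty .$$
\end{lemma}
\begin{proof}
Use the boxes $Q^j=\ell j+Q_\ell$, $j\in Q_M$, and put $p_j=\nabla g(j/M)$. If $\|h-g\|_\infty\le\delta$, then $\phi=g_N+\chi$ with $|\chi(k)|\le\delta N$. In the local coordinates $k\in\{0,\dots,\ell\}^d$ of $Q^j$, define
$$\zeta(k)=\min\Big\{1,\ \frac1{s\ell}\min_{i\le d}\min(k_i,\ell-k_i)\Big\},\qquad\psi=(1-s)\zeta\chi .$$
Then $\psi$ vanishes off the interior of the box, and $|\nabla\zeta|\le C/(s\ell)$. The sums of $|\log\zeta|$ over the interior and of $1-\zeta$ over the box are at most $Cs\ell^d$ for large $N$.

Put $a=(1-s)\zeta(k)$, so that $1-a\ge s$. The discrete product rule gives
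$$p_j+\nabla\psi(k)=a\,\nabla\phi(k)+(1-a)p',\qquad|p'-p_j|\le\frac{C_g}{s}\Big(\frac1M+\frac{\delta M}{s}\Big).$$
By the choice of $M$ and $\delta$, we have $p'\in O'$. Thus
$$V(p_j+\nabla\psi(k))\le V(\nabla\phi(k))+C_g(1-a).$$
Summing over all the boxes, and using $V\ge0$ at the uncovered sites, we get
$$\cH_N(\phi)\ge\sum_j\sum_{k\in Q^j}V(p_j+\nabla\psi(k))-C_gsN^d .$$

There are $O(MN^{d-1})$ sites outside the interiors of the boxes. At each of them $\chi$ ranges over a ball of radius $\delta N$, so together they contribute a factor $e^{o(N^d)}$. At the interior sites we change variables from $\chi$ to $\psi$, at the cost of a Jacobian of at most $e^{CsN^d}$. The remaining integral factorizes over the boxes and is at most $\prod_je^{-\ell^d\tau_\ell(p_j)}$.
\end{proof}

Apply Lemmas \ref{L9} and \ref{L10} to the potential $V(p+\cdot)$, where $p\in O$, and to $g=0$. Since $\lfloor N/M\rfloor$ takes all large integer values, we obtain
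$$-\liminf_\ell\tau_\ell(p)-Cs\le\liminf_Nm_N(0,\delta)\le-\limsup_\ell\tau_\ell(p)+Cs .$$
Hence $\tau=\lim\tau_\ell$ exists on $O$. By convexity the convergence is locally uniform. The functional $\Phi$ in \eqref{Phi} is therefore well defined, proper, convex and lower semicontinuous. For regular $g$, the two lemmas now give
\begin{align}
\liminf_Nm_N(g,\delta)&\ge-\int\tau(\nabla g)\dif x\quad\text{for all }\delta>0,\label{low}\\
\lim_{\delta\to0}\limsup_Nm_N(g,\delta)&\le-\int\tau(\nabla g)\dif x.\label{up}
\end{align}

Inequality \eqref{up} holds for \emph{every} smooth $g$. Suppose first that $\nabla g$ leaves $\overline O$ at some point. If $\cH_N(\phi)<\infty$, the averages of $\nabla\phi$ over boxes lie in $\overline O$. Taking a small macroscopic box around that point, we see that $m_N(g,\delta)=-\infty$ for small $\delta$ and large $N$. Otherwise $(1-s)g$ is regular. Since $V((1-s)p)\le V(p)+sV(0)$, the substitution $\phi\mapsto(1-s)\phi$ gives
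$$m_N(g,\delta)\le m_N((1-s)g,\delta)+Cs .$$
Apply \eqref{up} to $(1-s)g$, let $s\to0$, and use Fatou's lemma.

The cut-off in Lemma \ref{L10} needs uniform closeness to $g$, while the energy gives compactness only in $L^1$. The next lemma bridges this gap without any growth condition.

\begin{lemma}\label{L11}
For every $g\in H$,
$$\lim_{\delta\to0}\limsup_NN^{-d}\log\mu_N(\|h-g\|_{L^1}<\delta)\le-\Phi(g).$$
\end{lemma}
\begin{proof}
If $g$ is not $\cC$-valued a.e., then small balls have $\mu_N$-measure zero. So it suffices to bound $\mu_N^\circ$. Fix $r,\eta>0$. If $h\in H_N$ and $\|h-g\|_{L^1}<\delta$, then $\|h-\Pi_Ng\|_{L^1}<\delta$. Round each coordinate of $h-\Pi_Ng$ towards zero to a multiple of $\eta$. The result is a function $c\in H_N$ with
$$\|c\|_{L^1}<\delta,\qquad\|h-\Pi_Ng-c\|_\infty\le\sqrt m\,\eta .$$
Put $\beta=\sqrt m\,\delta/\eta$. For every $t>0$, the number of possible functions $c$ is at most
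$$e^{t\beta N^d}\Big(\sum_{i\in\mZ}e^{-t|i|}\Big)^{mN^d}.$$
With $t=\beta^{-1/2}$ this is $e^{\omega(\beta)N^d}$, where $\omega(\beta)\to0$ as $\beta\to0$.

Consider the function
$$\Lambda(f):=\mu_N^\circ(\|h-f\|_\infty\le\sqrt m\,\eta),\qquad f\in H_N.$$
It is log-concave by Pr\'ekopa's theorem, and it is invariant under lattice translations of $f$. Hence $\Lambda$ does not decrease when $f$ is replaced by an average of its translates. We use the average
$$\mathcal A_Nf=\sum_{k\in\mT_N}\Big(\int_{k/N+[0,1/N)^d}\rho_r\Big)f(\cdot-k/N).$$
We have $\|\mathcal A_Nc\|_\infty\le\delta\|\rho_r\|_\infty$, and $\mathcal A_N\Pi_Ng\to\rho_r*g$ uniformly. Therefore, for large $N$,
\begin{align*}
\mu_N^\circ(\|h-g\|_{L^1}<\delta)&\le\sum_c\Lambda(\Pi_Ng+c)\le\sum_c\Lambda(\mathcal A_N(\Pi_Ng+c))\\
&\le e^{\omega(\beta)N^d}\mu_N^\circ\big(\|h-\rho_r*g\|_\infty\le2\sqrt m\,\eta+\delta\|\rho_r\|_\infty\big).
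\end{align*}
Let $N\to\infty$, then $\delta\to0$, and then $\eta\to0$. By \eqref{up}, the left side of the claim is at most $-\int\tau(\nabla(\rho_r*g))$. Finally take the supremum over $r$ in \eqref{Phi}.
\end{proof}

\begin{lemma}\label{L12}
The measures $\mu_N$ satisfy {\bf (S)} with the functional \eqref{Phi}. If the sets $\cK_M$ are relatively compact in $L^2$, then $\nu_N^0$ is exponentially tight.
\end{lemma}
\begin{proof}
Let $\Phi(g)<\infty$ and fix $c_0\in\mathrm{Int}\,\cC$. The profiles
\begin{equation}\label{gs}
g_s:=(1-s)\,\rho_s*g+sc_0
\end{equation}
are regular and take their values in $\mathrm{Int}\,\cC$. They converge to $g$ in $L^2$ as $s\to0$, and
$$\int\tau(\nabla g_s)\dif x\le(1-s)\Phi(g)+s\tau(0).$$
On small uniform neighbourhoods of $g_s$, the measures $\mu_N$ and $\mu_N^\circ$ agree. So \eqref{low} gives
$$\liminf_NN^{-d}\log\int e^{-N^d|h-\xi|^2/2\lambda}\mu_N(\dif h)\ge-\Phi_\lambda(\xi).$$

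For the converse, use as coordinates the mean of $\phi$ and its increments along a spanning tree of $\mT_N$. Since $V\ge c|p|-C$, we get
$$\int\exp\Big(-\tfrac12\cH_N(\phi)-\frac{N^d|h-\xi|^2}{4\lambda}\Big)\dif\phi\le e^{CN^d}.$$
Hence there are $c',C>0$, depending on $\xi$ and $\lambda$ but not on $M\ge1$, such that
\begin{equation}\label{tail}
\int_{\cK_M^c}e^{-N^d|h-\xi|^2/2\lambda}\mu_N(\dif h)\le e^{-(c'M-C)N^d}.
\end{equation}
The set $\cK_M$ is bounded in $BV\cap L^2$. Its closure in $L^1$ is therefore compact in $L^1$ and contained in $H$. The function $|\cdot-\xi|^2$ is lower semicontinuous in $L^1$. Covering this closure by finitely many of the balls in Lemma \ref{L11}, we obtain
$$\limsup_NN^{-d}\log\int_{\cK_M}e^{-N^d|h-\xi|^2/2\lambda}\mu_N(\dif h)\le-\Phi_\lambda(\xi).$$
Together with \eqref{tail} for large $M$, this proves {\bf (S)}. The last assertion follows from \eqref{tail} and {\bf (S)} with $\xi=0$ and $\lambda=1$.
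\end{proof}

Two points remain. First, $h_0$ belongs to $\overline{D(\partial\Phi)}$. Indeed, the initial configurations are $\cC$-valued and their discrete gradients lie in the closed convex set $\overline O$. So $h_0$ is $\cC$-valued and $\nabla(\rho_s*h_0)$ takes its values in $\overline O$. The approximations \eqref{gs} of $h_0$ are then regular, and $\Phi$ is finite at them. Finally, $\{\Phi<\infty\}$ and $D(\partial\Phi)$ have the same closure.

Second, we check the two sufficient conditions in (c). Suppose that $V\ge c|p|^q-C$ with $q>2d/(d+2)$; we may assume $q\ge1$. The multilinear interpolations of the elements of $\cK_M$ are bounded in $W^{1,q}$, and hence in $L^{q'}$ for some $q'>2$. The step functions have comparable $L^{q'}$ norms. Thus $\cK_M$ is bounded in $BV\cap L^{q'}$, and so it is relatively compact in $L^2$. If $\cC$ is bounded, the same holds with $q'=\infty$.

Theorem \ref{T3} now follows from Lemma \ref{L12} and Theorems \ref{T2} and \ref{T1}.

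\end{document}
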